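\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem*{mainthm}{Main Theorem (Simplified form)}
\newtheorem*{mainthmG}{Main Theorem (General form)}
\newtheorem*{propA}{Proposition A}
\newtheorem*{propB}{Proposition B}
\newtheorem*{propC}{Proposition C}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{claim}{Claim}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\De}{\Delta}
\newcommand{\dde}{\partial\Delta}
\newcommand{\Deh}{\widehat{\Delta}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\id}{id}

\title{Critical points and bounded Siegel disks: a short proof}
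\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Benini and Fagella proved, for a class of entire functions, that a bounded invariant Siegel disk with rotation number in Herman's class has a critical point on its boundary if it interacts with only two singular values. We give a short proof of their theorem, with no division into cases. Apart from Herman's classical criterion, it uses only basic facts on Fatou components, path lifting and winding numbers. The argument allows any finite number of singular values and needs no separation hypothesis. In particular it applies to all polynomials.
\end{abstract}

\section{Introduction}

Let $f:\C\to\C$ be an entire function, either transcendental or a polynomial of degree at least two. The \emph{Fatou set} is the largest open set on which the iterates of $f$ form a normal family, and the \emph{Julia set} $\JJ(f)$ is the rest of the plane. A component of the Fatou set is \emph{wandering} if it is not eventually periodic. We write $S(f)$ for the set of \emph{singular values}, that is, the closure of the set of critical and asymptotic values. Over $\C\setminus S(f)$ the map $f$ is a covering.

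An invariant \emph{Siegel disk} is a Fatou component $\De$ on which $f$ is conformally conjugate to a rotation $\zeta\mapsto e^{2\pi i\theta}\zeta$ of the unit disk $\D$, with irrational \emph{rotation number} $\theta$. Whether $\dde$ has to contain a critical point depends on the arithmetic of $\theta$. \emph{Herman's class} $\HH$ consists of those $\theta$ for which all orientation preserving analytic circle diffeomorphisms with rotation number $\theta$ are analytically conjugate to a rotation. It contains the Diophantine numbers \cite{He1} and was determined by Yoccoz \cite{Yo}. For $\theta\in\HH$, Ghys \cite{Gh} found a critical point on $\dde$ whenever $\dde$ is a Jordan curve. Herman weakened this assumption as follows.

\begin{theorem}[Herman \cite{He2}]
Let $\De$ be a bounded invariant Siegel disk of an entire function $f$, with rotation number in $\HH$. If $f$ is injective on $\dde$, then $\dde$ contains a critical point.
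\end{theorem}

(For the formulation with $\HH$ in place of the Diophantine numbers, see the introductions of \cite{Re,CR}.) The difficulty is thus to prove injectivity on a boundary which is free of critical points and about whose topology nothing is known.

Herman settled the problem for $z^d+c$. Rogers announced a solution for all polynomials \cite{Ro1}, but his full paper \cite{Ro2} leaves open the possibility that $\dde$ is a Lakes of Wada continuum with a critical point in one of the lakes. Ch\'eritat and Roesch \cite{CR} treated polynomials with two critical values. Building on their work, Benini and Fagella \cite{BF2} treated bounded Siegel disks of transcendental functions of finite order having at most two singular values, with bounded orbits. They deduced this from a more general theorem, which we recall below.

Our purpose is to give a simpler proof of the theorem of Benini and Fagella. Several of their hypotheses are not needed in it, and we obtain the following.

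\begin{mainthm}
Let $f$ be an entire function with finitely many singular values. Every bounded invariant Siegel disk of $f$ with rotation number in $\HH$ has a critical point on its boundary.
\end{mainthm}

\subsection{Statement of results}

Throughout, $\De$ is a bounded invariant Siegel disk of $f$. The bounded components of $\C\setminus\ov\De$ are called \emph{hidden components}, and $\Deh$ denotes their union with $\ov\De$.

Two notions from \cite{BF2} are needed to state the result proved there. A finite set $S_\De\subset S(f)$ is the set of singular values \emph{interacting} with $\De$ if
\begin{itemize}
\item[(a)] the $\omega$-limit set $\omega(s)$ meets $\Deh$ for each $s\in S_\De$;
\item[(b)] the closure of $\bigcup_{s\in S(f)\setminus S_\De}\omega(s)$ is disjoint from $\Deh$;
\item[(c)] $S(f)\setminus S_\De$ has no accumulation point on $\dde$.
\end{itemize}
The \emph{Separation Property} means that two distinct periodic Fatou components never have more than one boundary point in common.

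\begin{theorem}[Benini--Fagella]
Suppose that $f$ has the Separation Property and no wandering domains, that the rotation number of $\De$ is in $\HH$, and that only two singular values interact with $\De$. Then $\dde$ contains a critical point.
\end{theorem}

We prove it in the following form.

\begin{mainthmG}
Let $\De$ be a bounded invariant Siegel disk of an entire function $f$. Assume that
\begin{itemize}
\item[\rm(i)] some neighborhood of $\Deh$ contains only finitely many singular values;
\item[\rm(ii)] no hidden component is wandering.
\end{itemize}
If the rotation number of $\De$ is in $\HH$, then $\dde$ contains a critical point.
\end{mainthmG}

The hypotheses of Benini and Fagella clearly give (ii), and they also give (i). Indeed, $\Deh$ is compact and forward invariant (Lemma~\ref{hat}), so by (b) it contains no point of $S(f)\setminus S_\De$. The latter set could then accumulate on $\Deh$ only at points of $\partial\Deh\subset\dde$, and this is excluded by (c).

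The simplified form follows as well, because a function with finitely many singular values has no wandering domains \cite{Su,EL,GK}. The iterates of such a function again have finitely many singular values, so the chain rule gives the periodic case.

\begin{corollary}
Let $f$ have finitely many singular values, and consider a cycle of bounded Siegel disks with rotation number in $\HH$. Then some disk of the cycle has a critical point on its boundary. This applies in particular to every polynomial.
\end{corollary}

\begin{remark}
To our knowledge the Corollary is new for polynomials with more than two critical values; compare \cite[Conjecture III]{DLZ}. The recent preprint \cite{PRW} rules out wandering domains with bounded orbit, which makes (ii) automatic. We do not use that result.
\end{remark}

The proof has three steps. In all of them \emph{we assume {\rm(i)}, {\rm(ii)} and that $\dde$ contains no critical point}, while $\theta$ may be any irrational number. We say that a map $F$ is a \emph{covering over} $Y$ if $F:F^{-1}(Y)\to Y$ is a covering map, where $F^{-1}(Y)$ need not be connected.

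First we push the singular values off $\dde$, without changing $f$ near $\Deh$.

\begin{propA}[Clearing the boundary]
There exist a Jordan domain $V\supset\Deh$, a finite set $E\subset\Deh\setminus\dde$ and a continuous map $F:\C\to\C$ such that $F=f$ on a neighborhood of $\Deh$ and $F$ is a covering over $V\setminus E$.
\end{propA}

The second step is the main one. We cut an annulus around $\dde$ into so many sectors that one of them misses the forward orbit of $E$. Its pullbacks miss this orbit too. Since they turn by the irrational angle $-\theta$, they fill the annulus.

\begin{propB}[Nothing is hidden]
The set $E$ is contained in $\De$.
\end{propB}

After this, nothing obstructs the continuation of $(f|_\De)^{-1}$ across $\dde$.

\begin{propC}[Injectivity]
The map $f$ is injective on $\dde$.
\end{propC}

For $\theta\in\HH$, Proposition C and Herman's theorem produce a critical point on $\dde$, contrary to our assumption. So the three propositions imply the Main Theorem.

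For comparison, the proof in \cite{BF2} also rests on Herman's argument, but it splits into three cases according to the position of the singular values. It uses a variant of Fatou's theorem on singular orbits, the Separation Property, a symmetry argument from \cite{CR}, Ma\~n\'e's hyperbolicity theorem for circle maps and a polynomial-like restriction. The finite order statement further requires dynamic rays and the separation theorem of \cite{BF1}. None of these appears below. The set $\Deh$ and its elementary properties come from \cite{He2,Ro2,CR}. Pulling back sectors which contain no critical value is a familiar device for rays landing at a fixed point, see \cite{GM}. Here an invariant curve inside $\De$ takes the place of the fixed point.

\section{Preliminaries and tools}

\subsection{Properties of the filled disk}

Let $h:\D\to\De$ be the linearizing map, $z_*=h(0)$ the fixed point, and $g:\De\to\De$ the inverse of $f|_\De$. For $0<r<1$ put $\De_r=h(\{|\zeta|<r\})$ and $\gamma_r=\partial\De_r$. We use $h$ to identify the Jordan curve $\gamma_r$ with $\R/\Z$, so that $g$ acts on it by $t\mapsto t-\theta$.

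The set $\Deh$ is compact and connected, its complement is connected, and $\partial\Deh\subset\dde$. It has arbitrarily small neighborhoods which are Jordan domains, bounded by level curves of the Riemann map of its complement.

\begin{lem}[Invariance]\label{hat}
We have $f(\Deh)\subset\Deh$ and $\Deh\cap\JJ(f)=\dde$. Every hidden component is a Fatou component.
\end{lem}

\begin{proof}
Clearly $f(\ov\De)\subset\ov\De$. If $H$ is a hidden component, then $f(H)$ is a bounded open set with $\partial f(H)\subset f(\partial H)\subset\ov\De$. The connected unbounded set $\C\setminus\Deh$ misses $\partial f(H)$, hence misses $f(H)$. So $f(\Deh)\subset\Deh$. By Montel's theorem $H$ lies in the Fatou set, while $\partial H\subset\dde\subset\JJ(f)$.
\end{proof}

\subsection{Orbits in the filled disk}

The next lemma is the only place where (ii) is used.

\begin{lem}[Enclosing orbits]\label{orbits}
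Every finite set $E\subset\Deh\setminus\dde$ is contained in a set $P\subset\Deh$ with finitely many connected components such that $f(P)\subset P$, the set $\ov P\cap\dde$ is finite, and $P\cap\De\subset\De_{r_0}$ for some $r_0<1$.
\end{lem}

\begin{proof}
Taking unions, we may assume $E=\{e\}$. By (ii) there are $k\ge0$ and $p\geq 1$ such that $f^k(e)$ and $f^{k+p}(e)$ lie in the same Fatou component $H\subset\Deh$. Join them by a path $\alpha\subset H$ and put
\[
P=\bigcup_{n\ge0}f^n\big(\{e\}\cup\alpha\big).
\]
Since $f^n(\alpha)$ meets $f^{n+p}(\alpha)$, this set has at most $k+p$ components. A bounded periodic Fatou component of an entire function is an attracting or parabolic basin or a Siegel disk \cite[Section 4]{Be}. Thus the sets $f^n(\alpha)$ either converge uniformly to a cycle or stay in a compact subset of a cycle of Siegel disks. They meet $\De$ only if $H=\De$. The last two assertions follow.
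\end{proof}

\section{Proof of Proposition A}

\begin{proof}[Proof of Proposition A]
By (i) there is a Jordan domain $V\supset\Deh$ such that $V\cap S(f)$ is a finite subset of $\Deh$.

Let $v\in S(f)\cap\dde$. It has finitely many preimages in $\Deh$. They lie in $\Deh\cap\JJ(f)=\dde$, so they are not critical. Choose an open neighborhood of each on which $f$ is univalent. The image of the rest of $\Deh$ is compact and omits $v$. Hence, if $D_v$ is a small enough disk centered at $v$, \emph{every component of $f^{-1}(D_v)$ which meets $\Deh$ is mapped homeomorphically onto $D_v$}. Let $W_v$ be the union of the other components. We take the disks $D_v\subset V$ pairwise disjoint and with $D_v\cap S(f)=\{v\}$.

As $v\in\dde$, there is a homeomorphism $\eta_v$ of $\C$ which is the identity outside a compact set $L_v\subset D_v$ and satisfies $\eta_v(v)\in\De$. Define
\[
F=\eta_v\circ f\ \text{ on each } W_v,\qquad F=f\ \text{ elsewhere.}
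\]
The maps $F$ and $f$ differ only on the sets $W_v\cap f^{-1}(L_v)$, which are closed in $\C$ and disjoint from $\Deh$. So $F$ is continuous and equals $f$ near $\Deh$.

By construction $F$ is a covering over each $D_v\setminus\{\eta_v(v)\}$, and over the complement of $\bigcup_v L_v$ nothing has changed. So we may take for $E$ the points $\eta_v(v)$ together with the singular values of $f$ in $\Deh\setminus\dde$.
\end{proof}

\section{Proof of Propositions B and C}

Fix $V,E,F$ as in Proposition A, and $P,r_0$ as in Lemma~\ref{orbits}. The sets $\Deh$, $P$ and $\ov{\De_r}$ are forward invariant under both $f$ and $F$. Thus \emph{if a set avoids one of them, so do its preimages}. We first construct the sides of the sectors.

\begin{lem}[Disjoint cuts]\label{cuts}
For every $N\geq1$ there exist $r\in(r_0,1)$, a Jordan domain $U\supset\Deh$ with $\ov U\subset V$, and pairwise disjoint simple arcs $\sigma_0,\dots,\sigma_N:[0,1]\to\C\setminus P$ such that
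\begin{itemize}
\item[\rm(1)] $F\circ\sigma_{j+1}=\sigma_j$ for $j<N$;
\item[\rm(2)] $\sigma_j$ starts at a point $z_j\in\gamma_r$ and has no other point in $\ov{\De_r}$;
\item[\rm(3)] $\sigma_j$ reaches $\partial U$, say for the first time at $t_j$, and $\sigma_j([t_j,1])\cap\Deh=\emptyset$.
\end{itemize}
\end{lem}

\begin{proof}
On each horizontal line which meets $\De$, consider the rightmost point of $\Deh$. This gives uncountably many points of $\dde$. There are only countably many periodic points and $\ov P\cap\dde$ is finite, so one of these points, $x$, is neither periodic nor in $\ov P$.

Let $w_r\in\gamma_r$ be a point of $\ov{\De_r}$ nearest to $x$. Then $w_r\to x$ as $r\to1$. Restrict $r$ to a sequence tending to $1$ along which $g^j(w_r)$ converges, say to $x_j$, for $j=0,\dots,N$. We have $x_0=x$ and $f(x_{j+1})=x_j$. The points $x_j$ are distinct, since $x$ is not periodic. They lie on $\dde$, so they are not critical. Hence on a small disk $B$ centered at $x$ there are univalent maps $\phi_0=\id,\phi_1,\dots,\phi_N$ with
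\[
\phi_j(x)=x_j,\qquad f\circ\phi_{j+1}=\phi_j .
\]
Shrink $B$ so that it misses $P$, the sets $\phi_j(B)$ are pairwise disjoint, and $F=f$ on all of them.

We now choose $U$ first and $r$ afterwards. Fix $y\in B$ with $y-x$ real and positive. The segment $(x,y]$ avoids $\Deh$, hence so do the arcs $\phi_j((x,y])$. Take $U$ so small that $\ov U\subset V$ and no $\phi_j(y)$ lies in $U$. Then take $r>r_0$ in our sequence so close to $1$ that, for all $j\le N$,
\[
g^j(w_r)\in\phi_j(B)\qquad\text{and}\qquad \phi_j([w_r,x])\subset U .
\]
Since $f^j$ is injective on $\phi_j(B)$, we get $\phi_j(w_r)=g^j(w_r)\in\gamma_r$.

Let $\sigma_0$ run along the segments $[w_r,x]$ and $[x,y]$, and put $\sigma_j=\phi_j\circ\sigma_0$. These arcs are pairwise disjoint and satisfy (1). By the choice of $x$ and $w_r$, the arc $\sigma_0$ is simple, avoids $P$, and meets $\ov{\De_r}$ only at its initial point. These properties pass to its preimages $\sigma_j$, which gives (2). Finally, $\sigma_j$ ends outside $U$ and can meet $\partial U$ only along its final part $\phi_j((x,y])$. This gives (3).
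\end{proof}

\begin{proof}[Proof of Proposition B]
We may assume $E\ne\emptyset$. Let $m\geq1$ be the number of components of $P$, and let $\varepsilon>0$ be the least distance between two of the points $0,\theta,\dots,m\theta$ of $\R/\Z$. As $\theta$ is irrational, there is $n$ such that
\begin{equation}\label{cover}
I\cup(I-\theta)\cup\dots\cup(I-n\theta)=\R/\Z
\quad\text{for every interval $I$ of length at least $\varepsilon$.}
\tag{$*$}
\end{equation}
Apply Lemma~\ref{cuts} with $N=m+n$. The arcs $\delta_j=\sigma_j([0,t_j])$ are pairwise disjoint and cross the closed annulus $A=\ov U\setminus\De_r$. Their initial points satisfy $z_{j+1}=g(z_j)$.

For $i\ne j$, let $I_{i,j}$ be the closed arc of $\gamma_r$ going in the positive direction from $z_i$ to $z_j$. The arcs $\delta_i$ and $\delta_j$ cut $A$ into two closed Jordan domains. We call the one containing $I_{i,j}$ the \emph{sector} $Q_{i,j}$. Its boundary consists of the \emph{base} $I_{i,j}$, the arcs $\delta_i$ and $\delta_j$, and an \emph{outer side} on $\partial U$. None of these four arcs meets $P$.

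\begin{claim}
If $i,j<N$ and $Q_{i,j}$ is disjoint from $P$, then so is $Q_{i+1,j+1}$.
\end{claim}

Write $Q=Q_{i,j}$ and $Q'=Q_{i+1,j+1}$, and orient their boundaries so that the bases are traversed in the positive direction. Since $Q$ is a closed Jordan domain in $V\setminus E$, there is a continuous map $G:Q\to\C$ with $F\circ G=\id$ and $G(z_i)=z_{i+1}$. By uniqueness of lifts, $G=g$ on $I_{i,j}$, so $G$ maps the base of $Q$ onto the base of $Q'$. For the same reason $G\circ\sigma_k=\sigma_{k+1}$ on $[0,t_k]$, for $k=i,j$.

After cancelling common arcs, the cycle $\partial Q'-G(\partial Q)$ therefore becomes a closed curve $\Lambda$ made of
\begin{itemize}
\item the outer side of $Q'$, and the image under $G$ of the outer side of $Q$;
\item for $k=i,j$, the part of $\sigma_{k+1}$ between the times $t_k$ and $t_{k+1}$.
\end{itemize}
All these arcs avoid $\Deh$. The first two do because $\partial U$ does. For the others, $\sigma_{k+1}(t)\notin\Deh$ when $t\ge t_{k+1}$ by (3), and also when $t\ge t_k$ by (3) and (1). Since $\Deh$ is connected, the winding number $\ind(\Lambda,\cdot)$ is constant on $\Deh$.

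The forward invariant set $P\cup\{z_*\}$ is disjoint from $Q$, hence from $G(Q)$. The curve $G(\partial Q)$ is contractible in $G(Q)$, so it has winding number zero about each point of this set. Thus, for every $w\in P$,
\[
\ind(\partial Q',w)=\ind(\Lambda,w)=\ind(\Lambda,z_*)=\ind(\partial Q',z_*)=0,
\]
where the last equality holds because $z_*\notin Q'$. So $w\notin Q'$, and the Claim is proved.

\medskip
The arcs $\delta_0,\dots,\delta_m$ cut $A$ into $m+1$ sectors, and each of the $m$ components of $P$ meets at most one of them. So one of these sectors, say $Q_{i,j}$ with $i,j\le m$, is disjoint from $P$. By the Claim, so are the sectors $Q_{i+k,j+k}$ for $0\le k\le n$. Their bases are the intervals $I_{i,j}-k\theta$, which cover $\gamma_r$ by \eqref{cover}.

These sectors then cover $A$. Indeed, each of the $N+1$ pieces into which $\delta_0,\dots,\delta_N$ cut $A$ is contained in $Q_{i+k,j+k}$ as soon as the midpoint of its base is. Hence $P\cap A=\emptyset$. As $E\subset P\subset U$, we conclude that $E\subset\De_r$.
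\end{proof}

\begin{proof}[Proof of Proposition C]
By Proposition B we have $E\subset\De_r$ for some $r<1$, so $F$ is a covering over the annulus $V\setminus\De_r$. The fundamental group of this annulus is generated by $\gamma_r$, which lifts to the closed curve $g(\gamma_r)$. Hence there is a continuous map $G:V\setminus\De_r\to\C$ with $F\circ G=\id$ and $G=g$ on $\gamma_r$. By uniqueness of lifts, $G=g$ on the connected set $\De\setminus\De_r$. Therefore $G(f(z))=z$ for $z\in\De\setminus\De_r$, and by continuity also for $z\in\dde$. So $f$ is injective on $\dde$.
\end{proof}

\end{document}
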